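\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathbb{D}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}

\begin{document}
\title{Deterministic Counting of $(1+\delta)\Delta$-Colorings\\ on All Graphs of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that approximates the number of proper $q$-colorings of an $n$-vertex graph of maximum degree $\Delta$ within relative error $\eps$. It runs in time $(n/\eps)^{O_\delta(1)}$ whenever $q\ge(1+\delta)\Delta$ and $q$ is at least polylogarithmic in $n/\eps$. The exponent does not depend on $\Delta$, and nothing is assumed about girth, codegrees or density. The best previous algorithm with such a running time needs $q\ge(2+\delta)\Delta$, while our leading constant matches the uniqueness threshold. The proof uses neither spatial mixing of colorings nor zero-freeness of their partition function. We instead continue analytically the inverse of the map from vertex weights to vertex deletion ratios, and we show that a Poincar\'e inequality suffices to control it.
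\end{abstract}

\section{Introduction}
Counting proper $q$-colorings is the central example of approximate counting with more than two spins. The Gibbs measure on the $\Delta$-regular tree is unique exactly when $q\ge\Delta+1$~\cite{Jon}, and approximation is NP-hard for even $4\le q<\Delta$~\cite{GSV}. The goal is therefore an efficient algorithm with about $\Delta$ colors.

Randomized algorithms have just reached this goal. The long-standing bounds were $2\Delta$~\cite{Jer} and $\frac{11}{6}\Delta$~\cite{Vig}, later lowered to $1.809\Delta$~\cite{CV} and, for large $\Delta$, to $(1+1/e+\delta)\Delta$~\cite{Yang}. Boban et al.~\cite{Bob} then proved optimal mixing of the Glauber dynamics for $q\ge(1+\delta)\Delta$ and large $\Delta$. Mizgerd~\cite{Miz} proved polynomial mixing for all $q\ge\Delta+2$, and reports an independent proof by Shi and Shao. These running times remain polynomial when $\Delta$ grows with $n$.

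Deterministic algorithms are far behind. The correlation decay method of Gamarnik and Katz~\cite{GK} was brought to $2.581\Delta+1$ colors by Lu and Yin~\cite{LY}. Lu, Yang, Zhang and Zhu~\cite{LYZZ} attained $q=\Delta+1$ for $\Delta=3$, as a step towards an optimal algorithm for general graphs. Zero-freeness gives $2\Delta$~\cite{LSS}, and coupling independence gives slightly less than $\frac{11}{6}\Delta$, and $1.809\Delta$ for large $\Delta$~\cite{CFG}. All of these algorithms are polynomial only for fixed $\Delta$. Yin and Zhang~\cite{YZ} recently made the exponent independent of $\Delta$ under the condition $q\ge(2+\delta)\Delta$. On general graphs a factor of two thus still separates deterministic from randomized counting.

\subsection{Our Results}
We remove this factor once the degree is polylogarithmic.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are a constant $C$ and a deterministic algorithm with the following property. Given a graph $G$ with $n\ge2$ vertices and maximum degree $\Delta$, a number $0<\eps\le1/2$, and an integer
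\[
q\ge\max\bigl\{(1+\delta)\Delta,\ \log_2^C(n/\eps)\bigr\},
\]
it computes the number of proper $q$-colorings of $G$ within a factor $1\pm\eps$ in time polynomial in $n/\eps$ and $\log q$. The degree of the polynomial depends only on $\delta$.
\end{theorem}

In particular, every inverse polynomial error is attained in polynomial time on all graphs with $\Delta\ge\log_2^{C+1}n$. The theorem falls short of the full conjecture in two ways. The slack $\delta$ is fixed, and errors below $n2^{-q^{1/C}}$ are not covered. So it is not an FPTAS in the unrestricted sense, and it says nothing about bounded degree.

\subsection{Our Techniques}
Allow each vertex $v$ to stay uncolored with weight $a_v$, and let $t_v=Z(G-v)/Z(G)$. For large $a$ these ratios can be computed by~\cite{YZ}, and we want them at $a=0$. Correlation decay and interpolation both need $t$ to respond mildly when all the $a_v$ change a little, which is an $\ell_\infty$ statement. A spectral gap gives only the $\ell_2$ statement, and the two can differ by a factor $\sqrt n$.

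Our main idea is to interpolate the inverse map $t\mapsto a$, which physicists call the equation of state. It is the gradient of a Legendre transform, as in the expansion of Plefka~\cite{Ple}. The diagrams of such an expansion have no bridges, and sums over bridgeless diagrams are bounded by operator norms~\cite{MS}. This suggests that $\ell_2$ information is enough. We prove it by showing that the cumulants of the model almost solve a recursion that contracts in a suitable tensor norm. The fixed point is holomorphic in $t$, so Barvinok's method~\cite{Bar} carries its values from high temperature to the point we need. We then solve $a(t)=0$ by gradient descent.

The coefficients of the recursion come from the hard-core model that describes one color class. This model was used by Yang~\cite{Yang} and by Boban et al.~\cite{Bob}, who control it through Kempe flips. We need derivatives of high order, and we obtain them from a three-color estimate related to that of Mizgerd~\cite{Miz}.

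\section{Preliminaries and the Equation of State}\label{sec:prelim}

\paragraph{Conventions.}
After decreasing $\delta$, assume $\Delta\le(1-\delta)q$. Put $B=2/\delta$ and $M=n/\eps$. If $q>M^2$, then $q^n$ is a valid answer by a union bound, so assume $q\le M^2$. Set
\[
L=\lceil C_1\log_2M\rceil,\qquad p=L^2,\qquad\text{and assume }q\ge L^{C_2}.
\]
The letters $c,C$ denote positive constants that depend only on $\delta$ and may change from line to line. We choose $C_1$ large compared with all of them, and $C_2$ last. We write $N[v]$ for the closed neighborhood of $v$, $x^S=\prod_{v\in S}x_v$ and $x(S)=\sum_{v\in S}x_v$. Operations on vectors are coordinatewise.

The indices of a tensor range over $V$ and are called \emph{legs}. Splitting the legs of $T$ into two nonempty groups gives a matrix. We let $\op{T}$ be the largest $\ell_2$ operator norm of these matrices, and $\|T\|_2$ the Euclidean norm of the entries. Homogeneous polynomials are identified with symmetric tensors. We often use Schur's test: a matrix with absolute row sums at most $\alpha$ and absolute column sums at most $\alpha'$ has norm at most $\sqrt{\alpha\alpha'}$.

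\paragraph{The hard-core model.}
For $H\subseteq V$ let $P_H(x)=\sum_Ix^I$, summed over the independent sets $I\subseteq H$. Put $P=P_V$ and $\rho_v(x)=x_vP_{V\setminus N[v]}(x)/P(x)$. For $x\ge0$, this is the probability that $v\in I$ when $I$ is drawn with probability proportional to $x^I$.

A positive vector $\lambda$ is \emph{subcritical} if some $\lambda'\ge\lambda$ satisfies
\[
\lambda'_v\le B/q\quad\text{and}\quad\sum_{u\in N[v]}\rho_u(\lambda')\le1-\delta/2\qquad\text{for all }v.
\]
In this case $\lambda(N[v])\le B$. A pair $(\lambda,r)$ is \emph{admissible} if $\lambda$ is subcritical, $0\le r\le q$, and $r\rho_v(\lambda)\le1+\delta/4$ for all $v$. Let $\D(\lambda,\eta)=\{t\in\mathbb C^V:\|t/\lambda-1\|_\infty<\eta\}$.

\paragraph{Colorings with vacancies.}
A \emph{system} $(G,r,a)$ has an integer $1\le r\le q$ and weights $a_v\ge0$. In a configuration $\sigma$, each vertex is vacant or has a color in $[r]$, and no edge is monochromatic. The weight of $\sigma$ is the product of $a_v$ over the vacant vertices. Let $Z=Z(G)$ be the total weight, and put $t_v=Z(G-v)/Z$.

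Order $V$. Let $k_v(\sigma,S)$ be $a_v$ plus the number of colors that do not appear on $N(v)\setminus\{u\in S:u>v\}$. Put $k_v(\sigma)=k_v(\sigma,\emptyset)$. If these numbers are positive, then under the Gibbs measure
\begin{equation}\label{eq:delete}
\frac{Z(G-S)}{Z}=\E\prod_{v\in S}\frac1{k_v(\sigma,S)}.
\end{equation}
Indeed, no factor depends on the value of the last vertex of $S$. Summing over that value cancels its factor, and we continue by induction. In particular $t_v=\E[1/k_v]$.

A system is \emph{regular} if $\delta q\le a_v+\max(r-\Delta,0)$ and $a_v\le Cq$ for all $v$, and if every function $f$ satisfies
\begin{equation}\label{eq:poincare}
\Var f\le C\sum_v\E\,\Var(f\mid\sigma_{V\setminus\{v\}}).
\end{equation}
Then $k_v$ and $1/t_v$ lie in $[\delta q,Cq]$. We quote three results.
\begin{enumerate}[(F1)]
\item \cite[Theorem 3.1]{Bob}. If $q$ is large in terms of $\delta$ and $\Delta\le(1-\delta)q$, then the uniform proper $q$-coloring satisfies \eqref{eq:poincare} with $C=C(\delta)$.
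\item \cite[Proposition 2.2]{Bob}. Suppose that \eqref{eq:poincare} holds and that changing $\sigma_u$ changes $f$ by at most $d_u$. Then $\|f-\E f\|_{L^m}\le Cm\|d\|_2$ for all $m\ge1$.
\item \cite[Section 2]{YZ}. Consider a spin system with a product measure $\pi$ and edge weights $w_{vu}(\cdot,\cdot)\in[0,1]$. Suppose that $\sum_{u\in N(v)}\E_\pi[1-w_{vu}(i,\sigma_u)]\le1/100$ for every vertex $v$ and spin $i$. Then $\E_\pi\prod_{uv}w_{vu}(\sigma_v,\sigma_u)$ can be approximated deterministically within relative error $\eps'$ in time polynomial in $n$, $1/\eps'$ and the number of spins.
\end{enumerate}
By (F1), $(G,q,0)$ is regular. A system with $100q\le a_v\le Cq$ is regular too: one vertex changes the conditional law at a neighbor by at most $1/(100q)$ in total variation, so path coupling gives \eqref{eq:poincare}. For such a system (F3) computes $t$. By (F2), every regular system satisfies
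\begin{equation}\label{eq:conc}
\|k_v-1/t_v\|_{L^m}\le Cm\sqrt q,\qquad\Pr\bigl[|t_vk_v-1|>q^{-1/4}\bigr]\le Ce^{-cq^{1/4}}.
\end{equation}

\paragraph{Recursion.}
Write $[x^V]$ for the coefficient of $x^V$, so that $Z=[x^V]e^{a\cdot x}P(x)^r$. For a power series $f(x)$ define
\[
\av f=Z^{-1}[x^V]\bigl(f(x)\,e^{a\cdot x}P(x)^r\bigr).
\]
Thus $\av{x^S}=Z(G-S)/Z$, and $\av\cdot$ vanishes on monomials that are not square-free. Substitute $x=t(1+z)$. With formal variables $J=(J_v)$, put
\[
\Psi(J)=\av{e^{J\cdot(1+z)}}=\sum_SJ^S\frac{Z(G-S)}{Z\,t^S},\qquad W(J)=\log\av{e^{J\cdot z}},\qquad X=\nabla W.
\]
Note that $W=\log\Psi-\sum_vJ_v$ and $X(0)=0$. Apply the identity $[x^V]f=[x^V]x_v\partial_vf$ to $f=e^{J\cdot z}e^{a\cdot x}P^r$. This gives our basic recursion,
\begin{equation}\label{eq:recursion}
\av{e^{J\cdot z}}=\av{e^{J\cdot z}(1+z_v)\Bigl(J_v+t_va_v+rt_v\frac{P_{V\setminus N[v]}(x)}{P(x)}\Bigr)}.
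\end{equation}
If $z$ did not fluctuate, it would say that $t_va_v+r\rho_v(t)=1$. The next theorem corrects this equation to very high accuracy. It is proved in Section~\ref{sec:contraction}.

\begin{theorem}[Equation of state]\label{thm:state}
There are $\eta=\eta(\delta)>0$ and, for each $G$ and $L$, a function $A(t,r)\in\mathbb C^V$ with the following properties.
\begin{enumerate}[(1)]
\item For each admissible $(\lambda,r_0)$, the function $A$ is holomorphic on $\D(\lambda,\eta)\times\{|r-r_0|<\eta q\}$. On this set $b_v:=1-r\rho_v(t)-t_vA_v(t,r)$ satisfies $|b_v|\le1/L$.
\item Let $(G,r,a)$ be a regular system whose vector $t$ is subcritical. Then $|t_va_v+r\rho_v(t)-1|\le1/L$, the pair $(t,r)$ is admissible, and $t_v|a_v-A_v(t,r)|\le e^{-L}$.
\end{enumerate}
The radius $\eta$ does not depend on the constants in the definition of a regular system.
\end{theorem}

\section{Algorithm}
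We use the following form of the interpolation method; compare \cite{Bar,YZ}.

\begin{lemma}\label{lem:extra}
Fix $s_*\in(0,1)$ and $c_*>0$, and put $h=\min(s_*,c_*/10)$. Let $s_1,\dots,s_d$ be real numbers with $|s_i-s_*-h(i-\frac12)/d|\le h/(4d)$. One can compute in polynomial time weights $w_i$ with $\sum_i|w_i|\le C^d$ such that
\[
\Bigl|f(1)-\sum_iw_if(s_i)\Bigr|\le Ce^{-cd}
\]
for every $f$ that is holomorphic and bounded by $1$ within distance $c_*$ of $[s_*,1]$. Here $c,C$ depend on $s_*,c_*$.
\end{lemma}
\begin{proof}
Let $g$ be the polynomial interpolating $f$ at the $s_i$. On the disc $|s-s_*|\le h$, Hermite's formula gives $|f-g|\le C2^{-d}$, and the Lagrange basis polynomials are bounded by $C^d$. Fix a polynomial $\chi$ with $\chi(0)=s_*$ and $\chi(1)=1$ that maps a disc about $0$ of radius greater than $1$ into the domain of $f$ \cite[Lemma 2.2.3]{Bar}. Let $\Sigma_k(f)$ be the sum of the Taylor coefficients of $f\circ\chi$ up to degree $k$. Cauchy's estimates give $|f(1)-\Sigma_k(f)|\le Ce^{-ck}$. They also bound $|\Sigma_k|$ by $C^{k+1}$ times the supremum on the disc $|s-s_*|\le h$. Take $\sum_iw_if(s_i)=\Sigma_k(g)$ with $k=\lfloor cd\rfloor$ and $c$ small.
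\end{proof}

Call $\lambda$ \emph{valid} if $(\lambda,q)$ is admissible and $\lambda_v\ge1/(2q)$ for all $v$. Its \emph{residual} is the vector $F(\lambda)=\lambda A(\lambda,q)$. We reach it along the path
\[
s\mapsto(s\lambda,r(s)),\qquad r(s)=\frac q{1+C_3(1-s)}.
\]
The large constant $C_3$ and the small constants $s_*,\gamma,c_2$ are fixed in Section~\ref{sec:main}. They depend only on $\delta$.

\paragraph{Procedure $\mathrm{Residual}(G,\lambda)$.}
\begin{enumerate}
\item Choose $d=\lceil C\log M\rceil$ nodes $s_i$ as in Lemma~\ref{lem:extra}, with every $r(s_i)$ an integer. This is possible because such points are $O(1/q)$ apart.
\item For each node $s=s_i$, let $\mathcal B$ be the box $\{a:\|a-1/(s\lambda)\|_\infty\le q\}$. Start at its center and repeat the following $2L$ times. Compute the vector $t(a)$ of $(G,r(s),a)$ within relative error $e^{-L}$ by (F3). Replace $a$ by the projection of $a+1/(s\lambda)-1/t(a)$ onto $\mathcal B$. Call the final vector $a^{(i)}$.
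\item Return $\sum_iw_is_i\lambda a^{(i)}$.
\end{enumerate}

\paragraph{Main algorithm.}
Let $V=[n]$, and sort the edges by their larger endpoint. Let $G_i$ be the spanning subgraph formed by the first $i$ edges.
\begin{enumerate}
\item Set $\lambda^{(0)}_v=1/q$ for all $v$.
\item For $i=1,\dots,|E|$, start from $\lambda=\lambda^{(i-1)}$ and repeat $L$ times
\[
\log\lambda\leftarrow\log\lambda+\gamma\cdot\mathrm{Residual}(G_i,\lambda).
\]
Call the result $\lambda^{(i)}$.
\item Return $\prod_{v=1}^n1/\lambda_v^{(i_v)}$, where $i_v$ is the number of edges inside $\{1,\dots,v\}$.
\end{enumerate}

The next lemma is proved in Section~\ref{sec:main}.

\begin{lemma}\label{lem:residual}
For valid $\lambda$, the procedure returns every coordinate of $F(\lambda)$ within $c_2/M^2$. Moreover, the Jacobian $\partial F/\partial\log\lambda$ differs from its transpose by at most $c_2/M^2$ in each entry.
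\end{lemma}

\section{Bounds}
We first study the hard-core ratio in \eqref{eq:recursion}. We then bound the Taylor coefficients of $X$, and the error made by truncating the ratio.

\subsection{Kempe components}
\begin{lemma}\label{lem:three}
In a finite graph, take a uniform proper $3$-coloring in which a root $w$ has color $1$ and certain \emph{fixed} vertices have color $3$. Let $K$ be the $\{1,2\}$-colored component of $w$, and let $e$ be the number of edges leaving $K$. Then $\E[|K|-e]\le1$.
\end{lemma}
\begin{proof}
Let $\{i,j\}=\{1,2\}$. Let $K_i$ be the part of $K$ with color $i$, and $e_i$ the number of edges from $K_i$ to color $3$. Call a set \emph{free} if it has no fixed vertex. Let $n_i$ count the free $\{i,3\}$-components that meet $K_i$. For $h\in\{1,2\}$, let $m_i^h$ count the free $\{h,3\}$-components of the graph with $K$ deleted that are adjacent to $K_i$.

Restoring $K_i$ adds $|K_i|$ vertices and $e_i$ edges to the $\{i,3\}$-colored subgraph. It does not increase the number of components that are not free. Hence $|K_i|-e_i\le n_i-m_i^i$. Exchanging colors $1$ and $2$ outside $K$ shows that $\E m_i^i=\E m_i^j$. It remains to prove $\E n_j\le\E m_i^j+\mathbf 1_{j=1}$.

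Condition on color class $i$. The free $\{j,3\}$-components $Q$ that avoid $w$ have independent uniform orientations. Let $K^Q$ be the $\{1,2\}$-component of $w$ after $Q$ is deleted. It does not depend on the orientation of $Q$, and only its vertices of color $i$ can have neighbors in $Q$. The component $Q$ meets $K_j$ exactly when some neighbor of $K^Q$ in $Q$ has color $j$. It is equally likely that some such neighbor has color $3$, and then $Q$ contains a component counted by $m_i^j$. Sum over $Q$. The component containing $w$ adds at most $\mathbf 1_{j=1}$.
\end{proof}

\begin{lemma}\label{lem:kempe}
Let $\lambda$ be subcritical and $u\in H\subseteq V$. Let $I,I'$ be independent hard-core samples on $H$, conditioned on $u\in I\setminus I'$. The component $K$ of $u$ in $G[I\cup I']$ satisfies $\E|K|\le2B$.
\end{lemma}
\begin{proof}
Condition at first only on $u\in I$. Draw a third independent sample $I''$ on $V$ with activities $\lambda'$. Give each element $v$ of $I$ or $I'$ a uniform mark in $[0,\lambda_v]$, and each element $v$ of $I''$ a uniform mark in $[0,\lambda'_v]$. Join two marked points if their vertices are equal or adjacent. Declare a point fixed if its vertex $v$ is outside $H$ or its mark exceeds $\lambda_v$.

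The joint density of the three marked samples is constant. So, given their union and the root point at $u$, they form a uniform coloring as in Lemma~\ref{lem:three}. Since $I''$ is independent of $(I,I')$, we have $\E e\le(1-\delta/2)\E|K|$. Therefore $\E|K|\le B$. Conditioning also on $u\notin I'$ costs a factor at most $2$.
\end{proof}

\subsection{Expansion of the hard-core ratio}
Fix a subcritical $\lambda$. Explore $K$ in Lemma~\ref{lem:kempe} by breadth-first search. For some $h=h(H,u)$ with $1\le h\le\lceil16B^2\rceil$, generation $h$ has expected size at most $1/(8B)$. Stop there. The outcome $\omega$ consists of the explored set $T$, its parts $T_1\subseteq I$ and $T_2\subseteq I'$, and its last generation $T_*$.

Whatever has been revealed, an unexamined vertex $w$ lies in a given sample with probability at most $\lambda_w$. So $T$ is dominated by $h$ generations of a branching process with binomial offspring of mean at most $B$. Thus
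\begin{equation}\label{eq:explore}
\E|T_*|\le\frac1{8B},\qquad\E e^{c|T|}\le2.
\end{equation}
Given $\omega$, the rest of the two samples is hard-core on the sets
\[
H_i=H\setminus\bigl(N[T\setminus T_*]\cup N(T_*\cap T_i)\bigr),\qquad i=1,2.
\]
The set $T_*$ lies in one sample, so $H_1$ and $H_2$ are nested and differ only inside $N(T_*)$. Sorting pairs of independent sets by $\omega$ gives the polynomial identity
\[
x_uP_{H\setminus N[u]}(x)P_{H-u}(x')=\sum_\omega x^{T_1}(x')^{T_2}P_{H_1}(x)P_{H_2}(x').
\]

Take a base point $t$ with nonzero coordinates at which no $P_H$ vanishes. Define
\[
Y_H=\frac{P_H(t(1+z))}{P_H(t)},\qquad\alpha_{H,u}=\frac{t_uP_{H\setminus N[u]}(t)}{P_H(t)},\qquad\pi_\omega=\frac{t^{T-u}P_{H_1}(t)P_{H_2}(t)}{P_{H\setminus N[u]}(t)P_{H-u}(t)},
\]
and $\Gamma_{H,u}=(1+z_u)Y_{H\setminus N[u]}-Y_{H-u}$. For $t=\lambda$ we have $\pi_\omega=\Pr[\omega]\le\lambda^{T-u}$. The relation $P_H=P_{H-u}+x_uP_{H\setminus N[u]}$ gives the first identity below. The polynomial identity, used once with $x'=t$ and once with $x=t$, gives the second:
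\begin{align}
Y_H-Y_{H-u}&=\alpha_{H,u}\Gamma_{H,u},\label{eq:Y}\\
\Gamma_{H,u}&=\sum_\omega\pi_\omega\bigl((1+z)^{T_1}Y_{H_1}-(1+z)^{T_2}Y_{H_2}\bigr).\label{eq:Gamma}
\end{align}

\begin{lemma}\label{lem:zero}
There is $\eta_1=\eta_1(\delta)>0$ such that, with base point $\lambda$ and $\|z\|_\infty\le\eta_1$, no $Y_H$ vanishes and
\[
|\log(Y_H/Y_{H'})|\le C\|z\|_\infty\,\lambda(H\setminus H')\qquad(H'\subseteq H).
\]
In particular $|\rho_v(\lambda(1+z))/\rho_v(\lambda)-1|\le C\|z\|_\infty$.
\end{lemma}
\begin{proof}
Put $\zeta=\|z\|_\infty$ and $\xi=C_0\zeta$ for a large constant $C_0$. We show $|\Gamma_{H,u}|\le\xi|Y_{H-u}|$ by induction on $|H|$. By \eqref{eq:Y} this implies $Y_H\neq0$ and $|\log(Y_H/Y_{H-u})|\le2\xi\lambda_u$, which proves the lemma.

Both $H_i$ lie in $H-u$, and $\lambda(H\setminus H_i)\le B|T|$. So \eqref{eq:Gamma}, the induction hypothesis and \eqref{eq:explore} give
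\[
\Bigl|\frac{\Gamma_{H,u}}{Y_{H-u}}\Bigr|\le\E\Bigl[\bigl(2\zeta|T|+2B\xi|T_*|\bigr)e^{4(\zeta+B\xi)|T|}\Bigr]\le C\zeta+\frac\xi4+C\xi^2.
\]
Here $C$ does not depend on $C_0$ once $\xi$ is small. Choose $C_0$ large and then $\eta_1$ small to make this at most $\xi$.
\end{proof}

From now on the base point $t$ lies in $\D(\lambda,\eta_1)$, and $r$ may be complex with $|r|\le2q$. Define tensors $U^{(m)}$ by the Taylor expansion
\begin{equation}\label{eq:U}
r\rho_v(t)\frac{Y_{V\setminus N[v]}}{Y_V}=r\rho_v(t)+\sum_{m\ge1}\sum_{w\in V^m}U^{(m)}(v;w)\,z_{w_1}\cdots z_{w_m}.
\end{equation}
The left side is the last term in the parenthesis of \eqref{eq:recursion}. It equals $\partial_{z_v}\,r\log P(t(1+z))$, so $U^{(m)}$ is symmetric in all $m+1$ legs. Write $U=U^{(1)}$.

\begin{lemma}\label{lem:linear}
The covariance matrix of the hard-core model at a subcritical $\lambda$ satisfies $\Cov\succeq\mathrm{diag}(\rho)/(1+B)$ and $\op{q\Cov}\le C$. There is $\eta=\eta(\delta)\le\eta_1$ such that $\op U\le C$ and $\op{(1+U)^{-1}}\le C$ whenever $(\lambda,r_0)$ is admissible, $t\in\D(\lambda,\eta)$ and $|r-r_0|<\eta q$.
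\end{lemma}
\begin{proof}
Let $y_v$ be the indicator that $I\cap N[v]=\emptyset$. Every function $f$ satisfies
\[
\E[(\mathbf 1_{v\in I}-\lambda_vy_v)f]=\lambda_v\E[y_v(f(I+v)-f(I))].
\]
Given $g\in\mathbb R^V$, put $f=\sum_vg_v\mathbf 1_{v\in I}$, $f'=f-\sum_vg_v\lambda_vy_v$ and $s=\sum_vg_v^2\rho_v$. The identity gives $\E f'=0$, $\E[ff']=s$ and
\[
\E[f'^2]=s+\sum_v\sum_{u\in N[v]}g_ug_v\lambda_u\lambda_v\E[y_uy_v]\le(1+B)s.
\]
So $\Var f\ge s/(1+B)$ by Cauchy--Schwarz.

At $(\lambda,r_0)$ we have $U=r_0(\Cov-\mathrm{diag}(\rho))$. Hence $1+U\succeq1-(1+\frac\delta4)\frac B{1+B}=\frac1{2(1+B)}$. By Lemma~\ref{lem:zero}, the map $\log t\mapsto q\rho(t)$ is holomorphic and bounded in $\ell_\infty$. By Cauchy's estimates, its Jacobian has absolute row sums at most $C$, and changes by at most $C\eta$ in that norm on $\D(\lambda,\eta)$. The Jacobian is symmetric, so the same bounds hold in operator norm. Take $\eta$ small.
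\end{proof}

A \emph{labeled tree} is a rooted tree whose nodes are labeled by vertices of $G$, with each label in the closed neighborhood of the label of its parent.

\begin{lemma}\label{lem:expand}
If $\eta_1$ is small enough, there is $\beta=\beta(\delta)>0$ such that for all $v$ and $m\ge1$,
\[
Y_{V\setminus N[v]}=\Bigl(1+\sum_{j=1}^{m-1}\sum_{\tau\in\mathcal T_j}c_\tau z_{w_1}\cdots z_{w_j}\Bigr)Y_V+R_m,\qquad R_m=\sum_{\tau\in\mathcal T_m}c_\tau z_{w_1}\cdots z_{w_m}(1+z)^{S_\tau}Y_{H_\tau}.
\]
Each term $\tau\in\mathcal T_m$ has a labeled tree with root label $v$ and $\ell_\tau$ other nodes. The vertices $w_i=w_i(\tau)$ and the elements of $S_\tau$ are the labels of distinct non-root nodes. The closed neighborhoods of the labels cover $V\setminus H_\tau$. Moreover:
\begin{enumerate}[(i)]
\item $\sum_{\tau\in\mathcal T_m}|c_\tau|e^{\beta\ell_\tau}\le(Cm)^m$.
\item $|c_\tau|\le(C/q)^{\ell_\tau}$. The terms with $\ell_\tau=\ell$ have at most $C^\ell(\ell+1)^{3m}$ \emph{shapes}. A shape fixes the unlabeled tree and the nodes that carry the $w_i$ and $S_\tau$. A shape and a labeling determine the term.
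\end{enumerate}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:zero} gives $|\alpha_{H,u}|\le2\lambda_u$ and $|\pi_\omega|\le\Pr[\omega]e^{C\eta_1|T|}$. For a set $S$ listed in search order we have
\begin{equation}\label{eq:tele}
(1+z)^S=1+\sum_{w\in S}z_w(1+z)^{S_{<w}}.
\end{equation}
Apply this to $T_1$ and $T_2$ in \eqref{eq:Gamma}. What is left without a factor $z_w$ is $\sum_\omega\pi_\omega(Y_{H_1}-Y_{H_2})$. By \eqref{eq:Y}, each difference is a signed sum of terms $\alpha_{H',u'}\Gamma_{H',u'}$ with distinct $u'\in N(T_*)$ and $H'\subsetneq H$. Expand these in the same way until none remain.

This writes $\Gamma_{H,u}$ as a sum of terms $c\,z_w(1+z)^SY_{H'}$, each coming from a chain of explorations. Let $\ell$ be the total size of the chain. For small $\beta$ and $\eta_1$, \eqref{eq:explore} gives
\[
\sum_\omega|\pi_\omega|e^{2\beta|T|}\,2B|T_*|\le\frac12,\qquad\sum_\omega|\pi_\omega|e^{2\beta|T|}|T|\le C.
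\]
Summing a geometric series yields $\sum|c|e^{2\beta\ell}\le C$.

Now start from $R_0=Y_{V\setminus N[v]}$. To pass from $R_j$ to $R_{j+1}$, write each term as
\[
(1+z)^SY_H=Y_V+\bigl((1+z)^S-1\bigr)Y_H+(Y_H-Y_V).
\]
Expand the second summand by \eqref{eq:tele}. Telescope the third over $u\in V\setminus H$ by \eqref{eq:Y}, and insert the expansion of $\Gamma$. Attach each new search tree to a node whose closed neighborhood contains its root. Within a chain, take that node in the preceding search tree.

If the current tree has $\ell$ non-root nodes, then $|S|\le\ell$ and $\lambda(V\setminus H)\le B(1+\ell)$. So one round multiplies the total weight $|c|e^{2\beta\ell}$ of a term by at most $C(1+\ell)$. Hence $\sum_{\mathcal T_m}|c_\tau|e^{2\beta\ell_\tau}(1+\ell_\tau)^{-m}\le C^m$, which gives (i).

Each non-root node contributes a factor at most $C/q$ to $|c_\tau|$. There are at most $C^\ell$ choices for the ordered search trees and their attachments within chains. Each of the $m$ rounds adds at most $(\ell+1)^3$ choices, namely where its nodes begin, where its chain is attached, and which node carries $w_j$. This gives (ii).
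\end{proof}

We use (ii) through \emph{random labelings}. Given a shape, let each child take each vertex in the closed neighborhood of its parent's label with probability $1/q$. Otherwise it takes a dummy label, as do all its descendants. A sum of $|c_\tau|$ times a nonnegative function of the labels, over the terms of one shape, is at most $C^\ell$ times the expectation of that function. Here the function is set to zero on dummy labels.

\begin{lemma}\label{lem:tensor}
There is $\theta=q^{-c}$ with the following property. Let $1\le m\le p$. Contract disjoint blocks of legs of $U^{(m)}$, each of size at least two, with tensors $\kappa$ satisfying $\op\kappa\le1$. Let $\tilde U$ be the result, and suppose that the leg $v$ remains. Then $\|\tilde U(v;\cdot)\|_2\le L^{Cm}\theta^m$ for every $v$. If another leg remains, then $\op{\tilde U}\le L^{Cm}\theta^{m-1}$.
\end{lemma}
\begin{proof}
Let $g:V^m\to[0,1]$, and let $\mu$ bound $\E g(w)$ under all random labelings. By Lemma~\ref{lem:expand}, the terms with $\ell_\tau=\ell$ contribute to $\sum_\tau|c_\tau|g(w)$ at most $(Cm)^me^{-\beta\ell}$, and also at most $C^\ell(\ell+1)^{3m}\mu$. Take the geometric mean with a small weight $c'$ on the second bound, and sum over $\ell$. We obtain
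\begin{equation}\label{eq:diffuse}
\sum_{\tau\in\mathcal T_m}|c_\tau|g(w)\le L^{Cm}\mu^{c'}.
\end{equation}

Suppose that $k$ legs are contracted. Fix the values of $i\ge1$ remaining legs. By symmetry, one of them may serve as the root in Lemma~\ref{lem:expand}, and $U^{(m)}$ is then $r\rho_{\mathrm{root}}(t)=O(1)$ times the symmetrization of the coefficients $c_\tau$. Let $g$ be the product of the $|\kappa|$ and the indicators of the other $i-1$ prescribed values.

In a random labeling, reveal the $w_j$ in order of depth. Each takes any given value with conditional probability at most $1/q$. Also, when one leg of $\kappa$ is fixed, the sum of $|\kappa|^2$ over the others is at most $1$. Summing in reverse order therefore gains a factor $1/q$ in $\E g^2$ for every prescribed leg, and for every leg of a block except its first. So $\E g\le(\E g^2)^{1/2}\le q^{-(i-1)/2-k/4}$.

Put $\theta=q^{-c'/4}$. By \eqref{eq:diffuse}, the sum of $|\tilde U|$ with $i$ legs fixed is at most $L^{Cm}\theta^{2(i-1)+k}$. Since $\tilde U$ has $m+1-k$ legs, Schur's test gives the bound on $\op{\tilde U}$. The other bound follows from $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$.
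\end{proof}

\subsection{Cumulants}
Let $X_j$ be the part of degree $j$ of the vector field $X$. It is a tensor with $j+1$ legs.

\begin{lemma}\label{lem:cumulant}
In a regular system, $\op{X_j}\le L^{C_4j}$ for $1\le j\le2p$, where $C_4=C_4(\delta)\ge1$.
\end{lemma}
\begin{proof}
All degrees in this proof are at most $2p+1$. By \eqref{eq:delete}, $\Psi=\E\,\Xi_\sigma$, where
\[
\Xi_\sigma(J)=\sum_S\prod_{w\in S}\frac{J_w}{t_wk_w(\sigma,S)}.
\]
A \emph{move} $\sigma\to\sigma'$ changes one vertex $v$. Let $Q(\sigma,\sigma')$ be its probability under a heat-bath update of $v$.

\emph{Step 1: the factors of $\Xi_\sigma$.} A \emph{class} at $w$ is a nonempty set $\{u\in N(w):\sigma_u=i\}$, $i\in[r]$, whose members all come after $w$. With $k=k_w(\sigma)$, the number $k_w(\sigma,S)$ is $k$ plus the number of classes contained in $S$. Newton's difference formula gives
\[
\frac1{t_wk_w(\sigma,S)}=\sum_{T\subseteq S}g_w(T),\qquad g_w(T)=\frac{(-1)^mm!}{t_wk(k+1)\cdots(k+m)}
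\]
if $T$ is a union of $m$ classes, and $g_w(T)=0$ otherwise. Let $g'$ be the same function for $\sigma'$.

Call $(w,T)$ a \emph{link}, with support $T\cup\{w\}$. For $|S|,i\le2p+1$, let $\sum^{S,i}$ run over the links whose support has exactly $i$ vertices outside $S$ and, if $S\ne\emptyset$, meets $S$. We claim that for $S\ne\emptyset$ each of
\begin{equation}\label{eq:links}
\sum\nolimits^{S,i}|g|,\qquad\sum\nolimits^{\emptyset,i}|g'-g|,\qquad\sum_{\sigma'}Q(\sigma,\sigma')\sum\nolimits^{S,i}|g'-g|
\end{equation}
is at most $L^{C(i+1)}$.

For fixed $w$, the sum of $|g_w(T)|$ is at most $C$ times the sum of $(\delta q)^{-m}$ over ordered $m$-tuples of classes. At most $i$ of these classes avoid $S$, and each has at most $q$ choices. The others have at most $|S|$ choices. So the sum is at most $C^{i+1}$. It gains a factor $L^C/q$ each time a further class is required to meet $S$ or to be a prescribed class. If $w\notin S$, some class must meet $S$, and there are at most $q|S|$ such $w$. This proves the first bound.

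A move at $v$ affects only $w\in N(v)$. If $T$ is a union of the same classes in $\sigma$ and $\sigma'$, then $|g'-g|\le L^C|g|/q$, because $k$ changes by at most one. Otherwise we use $|g'-g|\le|g|+|g'|$, and each nonzero term involves the class of the old or new color of $v$. In both cases we gain $L^C/q$. This pays for the choice of $w$ in the second sum, and for the choice of $v\in N(w)$ in the third.

The third sum needs a second gain when $w\notin S$. It comes from a class meeting $S$, unless the class of the old or new color is the only such class. In that case one of three things happens.
\begin{itemize}
\item The vertex $v$ lies in $S$.
\item The new color appears on $S$. This has probability at most $|S|/(\delta q)$ for each $v$.
\item The old color appears on $S$, and at most $|T|+1$ neighbors of $w$ have it.
\end{itemize}
For fixed $w$ these moves have total $Q$-weight at most $L^C$ instead of $q$. This proves the claim.

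\emph{Step 2: the logarithm.} Regard $\Xi_\sigma$ as a polynomial in the quantities $J_wg_w(T)$. In $\log\Xi_\sigma$, a product of $j$ links has coefficient at most $j^{j+1}$ in absolute value, and its supports cover at most $j$ vertices. The coefficient vanishes unless the supports form a connected hypergraph, since $\Xi_\sigma$ factors over vertex-disjoint families of links.

List the links of a connected family so that the first contains a given vertex $u$ and each later one meets the earlier ones. Summing by \eqref{eq:links} shows:
\begin{enumerate}[(a)]
\item In $\log\Xi_\sigma$, the monomials of degree $j$ that contain $J_u$ have total absolute coefficient at most $L^{Cj}$.
\item The same holds for $\log\Xi_{\sigma'}-\log\Xi_\sigma$ after summing over $\sigma'$ with weights $Q$. To see this, telescope the difference of products in the listed order. The factors before the difference then depend only on $\sigma$, and those after it are bounded for each fixed $\sigma'$.
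\item For each move, all monomials of degree $j$ in $\log\Xi_{\sigma'}-\log\Xi_\sigma$ have total absolute coefficient at most $L^{Cj}$. Here we start the list at the link that carries the difference.
\end{enumerate}
Properties (b) and (c) pass to $h=\Xi_{\sigma'}/\Xi_\sigma-1$ on expanding the exponential. Let $h_j$ be its part of degree $j$, paired with a tensor $T$ with $j$ legs. Schur's test gives, for every $\sigma$,
\begin{equation}\label{eq:h}
\sum_{\sigma'}Q(\sigma,\sigma')\,|h_j[T]|^2\le L^{Cj}\|T\|_2^2.
\end{equation}

\emph{Step 3: the Poincar\'e inequality.} Put $D_\sigma=\Xi_\sigma/\Psi$. Let $d_j$ be the norm of its part of degree $j$, viewed as a map from tensors to $L^2$. Then $d_0=1$, $\E D_\sigma=1$ and $D_{\sigma'}-D_\sigma=D_\sigma h$. Apply \eqref{eq:poincare} to the part of degree $j\ge1$, which has mean zero. In each product, first contract the $j-i$ legs belonging to $D_\sigma$, and then use \eqref{eq:h} on the other $i$ legs. This gives $d_j\le C\sum_{i=1}^jL^{Ci}d_{j-i}$, so $d_j\le L^{Cj}$.

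\emph{Step 4: two groups of legs.} We have
\[
\frac{\Psi(J+J')}{\Psi(J)\Psi(J')}=\E\Bigl[D_\sigma(J)D_\sigma(J')\frac{\Xi_\sigma(J+J')}{\Xi_\sigma(J)\Xi_\sigma(J')}\Bigr].
\]
View a part of bidegree $(i,j)$ as a matrix between the $J$-legs and the $J'$-legs. Its operator norm is submultiplicative under products of series. The logarithm of the last fraction has only parts with $i,j\ge1$, of norm at most $L^{C(i+j)}$ by (a) and Schur's test. The fraction itself obeys a bound of the same form, for every $\sigma$. By Step 3 and Cauchy--Schwarz, so does the expectation, and hence so does its logarithm $W(J+J')-W(J)-W(J')$. For $i,j\ge1$, the part of bidegree $(i,j)$ of this series is $\binom{i+j}i$ times the corresponding splitting of the part of degree $i+j$ of $W$. The lemma follows.
\end{proof}

\subsection{The remainder}
Let $\mathcal R_v(J)=r\rho_v(t)\av{e^{J\cdot(1+z)}(1+z_v)R_p/Y_V}/\Psi(J)$, with $R_p$ from Lemma~\ref{lem:expand}.

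\begin{lemma}\label{lem:rem}
Consider a regular system with subcritical $t$. The coefficients of degree at most $L$ of all the series $\mathcal R_v$ have total absolute value at most $L^{-L}$.
\end{lemma}
\begin{proof}
The coefficients of degree $j$ of $1/\Psi$ have total absolute value at most $(Cn)^j$. As $p=L^2$ and $C_1$ is large, it suffices to prove
\begin{equation}\label{eq:goal}
\bigl|\av{(1+z)^S(1+z_v)R_p/Y_V}\bigr|\le3e^{-p}\qquad(|S|\le L).
\end{equation}
Call $\tau\in\mathcal T_p$ \emph{short} if $\ell_\tau\le\ell_0=C_5\,p\log L$, for a large $C_5=C_5(\delta)$, and \emph{long} otherwise. Note that $C^{\ell_0}\le L^{Cp}$, and that $P(t)/P_{H_\tau}(t)\le e^{B(1+\ell_\tau)}$.

\emph{Short terms.} Fix a short term, and put $H=H_\tau$ and $S'=S\cup\{v\}\cup S_\tau$. We may assume that this union is disjoint, since otherwise the term vanishes. Let $O=S'\cup\{w_1,\dots,w_p\}$, and let $j_u$ be the multiplicity of $u$ among the $w_i$. Modulo $x_u^2$, the factor belonging to $u$ is $\pm x_u/t_u$ if $u\in S'$, and $\pm(1-j_ux_u/t_u)$ otherwise. The factor $P_H/P$ confines color $1$ to $H$.

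So, up to sign, $Z\av{(1+z)^{S'}z_{w_1}\cdots z_{w_p}P_H/P}$ is a modified partition function. A vertex $u\in S'$ must be vacant and has weight $1/t_u$. Every other $u\in O$ has vacancy weight $a_u-j_u/t_u$.

Fix the configuration outside $O$, and let $\nu_u$ be the total modified weight of the values then allowed at $u\in O$. Remove the constraints inside $O$ by inclusion--exclusion. The signed count of connected spanning subgraphs of a graph is at most its number of spanning trees in absolute value. A component with $i\ge2$ vertices has at most $q\le q^{i/2}$ common colors. Hence the modified sum over $O$ has absolute value at most
\[
\prod_{u\in O}\bigl(|\nu_u|+(|O|+1)\sqrt q\bigr).
\]
The unmodified sum over $O$ is at least $(\delta q)^{|O|}$.

We always have $|\nu_u|\le C(1+j_u)q$. Let $g$ be the number of $u\notin S'$ with $j_u=1$. For these $u$ we have $|\nu_u|\le|k_u(\sigma)-1/t_u|+|O|+1$. By H\"older's inequality and \eqref{eq:conc}, the term contributes at most $|c_\tau|L^{Cp}q^{-g/2}$ to \eqref{eq:goal}.

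If $g<p/2$, then at least $p/4$ nodes have a label that lies in $S$ or repeats an earlier label. A random labeling does this with probability at most $2^\ell((\ell+L+1)/q)^{p/4}$. By Lemma~\ref{lem:expand}(ii), the short terms contribute at most $L^{Cp}q^{-p/4}\le e^{-p}$ in total.

\emph{Long terms.} We use the hidden hard-core model of~\cite{Yang}. Draw $\sigma$, and resample every vertex of color $1$ from its conditional law given that it avoids color $1$. Call the result $\tilde\sigma$. Let $\tilde k$ be defined as $k$ for the system without color $1$, and put $\xi_u=1/\tilde k_u(\tilde\sigma)$. The probability of $\tilde\sigma$ is its weight times $P(\xi)/Z$.

Let $\Lambda$ be the linear functional with $\Lambda(x^T)=\prod_{u\in T}1/\tilde k_u(\tilde\sigma,T)$ that vanishes on all other monomials. Write $Y_H(\xi)=P_H(\xi)/P_H(t)$. Applying \eqref{eq:delete} to the system without color $1$ gives, for every polynomial $f$,
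\[
\av{f/Y_V}=\E\bigl[\Lambda(f)/Y_V(\xi)\bigr].
\]
We have $0\le\Lambda(x^T)\le\xi^T$. Put $\mu=\max(1,\max_u\xi_u/t_u)\le C$. A term $\tau$ then contributes to the integrand at most
\begin{equation}\label{eq:long}
|c_\tau|(1+\mu)^p\mu^{L+1+\ell_\tau}\,Y_{H_\tau}(\xi)/Y_V(\xi).
\end{equation}

The numbers $\tilde k_u(\tilde\sigma)$ and $k_u(\sigma)$ differ by at most one plus the number of neighbors of $u$ with color $1$. That number is at least $i$ with probability at most $\delta^{-i}/i!$. Together with \eqref{eq:conc}, this shows that $\|\xi/t-1\|_\infty\le Cq^{-1/4}$ outside an event of probability at most $Cne^{-cq^{1/4}}$.

Outside that event, Lemma~\ref{lem:zero} bounds \eqref{eq:long} by $|c_\tau|C^pe^{\beta\ell_\tau/2}$. By Lemma~\ref{lem:expand}(i), the long terms then sum to at most $(Cp)^pe^{-\beta\ell_0/2}\le e^{-p}$.

On the exceptional event, write the sum of the long terms as $Y_{V\setminus N[v]}$ minus the polynomial multiple of $Y_V$ in Lemma~\ref{lem:expand} minus the short terms. Bound each piece as in \eqref{eq:long}, using $P_H(\xi)\le P(\xi)$. The total is at most $L^{Cp}$, and $L^{Cp}ne^{-cq^{1/4}}\le e^{-p}$. This proves \eqref{eq:goal}.
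\end{proof}

\section{Contraction}\label{sec:contraction}
We now turn \eqref{eq:recursion} into a fixed-point equation for $X$ in which $a$ does not appear.

Put $\varrho=L^{-C_4-1}$. For a polynomial vector field $X$ with $X(0)=0$, define
\[
\|X\|=\sum_{j\ge1}\varrho^j\op{X_j}.
\]
The coordinatewise product satisfies $\|XX'\|\le\|X\|\|X'\|$. To see this, split the legs of a homogeneous product into inputs and outputs, with the coordinate $v$ an output. Apply first a factor that has an input leg. Then, for each $v$, apply the slice of the other factor, whose Euclidean norm is at most its norm $\op\cdot$.

For $w\in V^m$ and $I\subseteq[m]$, let $\partial^I=\prod_{i\in I}\partial/\partial J_{w_i}$. If $I$ has least element $i$, put $X_I=\partial^{I-i}X_{w_i}$. Define
\begin{equation}\label{eq:Phi}
\Phi_v[X]=\sum_{m=1}^{p-1}\sum_{w\in V^m}U^{(m)}(v;w)\sum_{I_0,\Pi}\partial^{I_0}(1+X_v)\prod_{I\in\Pi}X_I,
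\end{equation}
truncated at degree $L$. Here $I_0\subseteq[m]$, $\Pi$ is a partition of $[m]\setminus I_0$, and the term with $m=1$, $I_0=\emptyset$ is omitted. Let $b[X]$ be the constant term of $\Phi[X]$.

For the field $X=\nabla W$ of a system, insert Lemma~\ref{lem:expand} with $m=p$ into \eqref{eq:recursion}. Each factor $z_w$ acts as $\partial/\partial J_w$ on $(1+X_v)e^W$. Dividing by $e^W$ gives, up to degree $L$,
\begin{equation}\label{eq:true}
1=(1+X_v)\bigl(t_va_v+r\rho_v(t)+J_v+(UX)_v\bigr)+\Phi_v[X]+\mathcal R_v.
\end{equation}
Only the parts of $X$ of degree at most $2p$ enter this equation.

\begin{lemma}\label{lem:Phi}
Let $\lambda$ be subcritical, $t\in\D(\lambda,\eta_1)$ and $|r|\le2q$. Consider fields of degree at most $2p$ with $\|X\|\le1$. On this set, the maps $X\mapsto b[X]$ and $X\mapsto\Phi[X]-b[X]$ are bounded by $L^{-2}$ and are $L^{-2}$-Lipschitz, with values measured in $\|\cdot\|_\infty$ and $\|\cdot\|$ respectively.
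\end{lemma}
\begin{proof}
Split $1+X_v$ into its two summands. Each term of \eqref{eq:Phi} is then multilinear in at most $m+1$ copies of $X$. Call $\partial^{I_0}X_v$, if present, the \emph{root factor}. Replace every copy of $X$ by a homogeneous part with $\op\cdot\le1$, and ignore for now the numerical factors produced by differentiation.

Each factor has some $w$-legs, which are summed against $U^{(m)}$, and some $J$-legs. A non-root factor without $J$-legs has at least two $w$-legs, because $X(0)=0$. Absorb these factors into $U^{(m)}$ to get a tensor $\tilde U$ as in Lemma~\ref{lem:tensor}. Call the other non-root factors \emph{open}. We claim that the term has norm at most $L^{Cm}\theta^{m/2}$.

If the term has no $J$-legs, its $v$-th entry is at most $\|\tilde U(v;\cdot)\|_2$ by Cauchy--Schwarz. Otherwise split its legs into inputs and outputs, with $v$ an output and at least one input. There are two cases.
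\begin{enumerate}[(1)]
\item \emph{The root factor has an input leg.} Apply it first, as a map of norm at most $1$ from its inputs to its other legs, among them $v$. For each $v$, apply next the tensor obtained by contracting $\tilde U(v;\cdot)$ with the open factors. Each open factor has norm at most $1$ from its $w$-legs to its $J$-legs. So this tensor has Euclidean norm at most $L^{Cm}\theta^m$.
\item \emph{All input legs belong to open factors.} Then $m\ge2$, because of the omitted term. First apply the open factors that have inputs, as maps from their inputs to their other legs. Next apply $\tilde U$, as a map from the $w$-legs just produced to $v$ and the remaining $w$-legs. Then apply the other open factors, from their $w$-legs to their $J$-legs. Finally, for each $v$, apply the slice of the root factor. The second step has norm at most $L^{Cm}\theta^{m-1}$, and the others have norm at most $1$.
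\end{enumerate}
This proves the claim. Each derivative costs a factor at most $2p/\varrho$ in the weighted norm, and a term has at most $m$ derivatives. There are at most $L^{Cm}$ terms for each $m$. So both the bounds and the Lipschitz constants are at most $\sum_{m\ge1}L^{Cm}\theta^{m/2}$. This is at most $L^{-2}$ when $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:state}]
Take $\eta$ from Lemma~\ref{lem:linear}, and let $(t,r)$ be as in part (1). On fields of degree at most $L$ define
\[
\mathcal F(X)=-(1+U)^{-1}\Bigl(J+X\,\bigl(J+UX-b[X]\bigr)+\Phi[X]-b[X]\Bigr),
\]
truncated at degree $L$. We have $\|J\|=\varrho\le L^{-2}$. By Lemmas~\ref{lem:linear} and~\ref{lem:Phi}, on the ball $\|X\|\le2/L$ this map is bounded by $C/L^2$ and is $(C/L)$-Lipschitz. It is therefore a contraction of the ball with ratio at most $1/2$.

Its fixed point $X^*$ is the uniform limit of the iterates of $0$. Hence $X^*$ is holomorphic in $(t,r)$, and it does not depend on the admissible pair we started from. Define
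\[
A_v(t,r)=\bigl(1-r\rho_v(t)-b_v[X^*]\bigr)/t_v.
\]
Part (1) follows from Lemma~\ref{lem:Phi}.

For part (2), let $X$ be the field of the system truncated at degree $2p$, and let $\bar X$ be its truncation at degree $L$. Lemma~\ref{lem:cumulant} gives $\|X\|\le2/L$ and $\|X-\bar X\|\le L^{-L}$. The constant term of \eqref{eq:true} reads
\begin{equation}\label{eq:const}
t_va_v+r\rho_v(t)=1-b_v[X]-\mathcal R_v(0).
\end{equation}
By Lemmas~\ref{lem:rem} and~\ref{lem:Phi}, the right side is within $1/L$ of $1$. Since $a\ge0$, the pair $(t,r)$ is admissible.

Substitute \eqref{eq:const} into \eqref{eq:true} and solve for $(1+U)X$. The same two lemmas give $\|\bar X-\mathcal F(\bar X)\|\le CL^{-L}$, so $\|\bar X-X^*\|\le CL^{-L}$. Thus $\|b[X]-b[X^*]\|_\infty\le CL^{-L}$. Now \eqref{eq:const} yields $t_v|a_v-A_v(t,r)|\le CL^{-L}\le e^{-L}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

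\begin{proof}[Proof of Lemma~\ref{lem:residual}]
\emph{The path.} Every $s\lambda$ with $0<s\le1$ is subcritical, and $q\rho_v(s\lambda)\le q\rho_v(\lambda)+C(1-s)$. For $s\ge1/2$ this follows from Lemma~\ref{lem:zero}, and for $s<1/2$ from $q\rho_v\le B$. So $(s\lambda,r(s))$ is admissible if $C_3$ is large. By Theorem~\ref{thm:state}(1), the function
\[
f_v(s)=s\lambda_vA_v(s\lambda,r(s))
\]
is holomorphic and bounded by $C$ within a constant distance $c_*$ of $[s_*,1]$. Its value at $1$ is $F_v(\lambda)$.

\emph{The nodes.} Fix a node $s\le2s_*$, and write $r=r(s)$. For $a\in\mathcal B$ put $\bar k(a)=1/t(a)-a$. Since $t_v=\E[1/k_v]$, the coordinates of $\bar k(a)$ lie in $[0,q]$. If $s_*$ is small, then for all $a\in\mathcal B$ we have
\[
100q\le a_v\le3q/s_*,\qquad t_v(a)\le4Bs_*/q,\qquad t(a)\in\D(s\lambda,\eta/4).
\]
These systems are regular, and their vectors $t(a)\le1/(100q)$ are subcritical. Theorem~\ref{thm:state}(2) gives
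\begin{equation}\label{eq:node}
\|A(t(a),r)-a\|_\infty\le Cqe^{-L}\qquad(a\in\mathcal B).
\end{equation}

The procedure iterates the map $a\mapsto1/(s\lambda)-\bar k(a)$, which sends $\mathcal B$ to itself. By Brouwer's theorem it has a fixed point $a^*$, and $t(a^*)=s\lambda$. On $\D(s\lambda,\eta)$, the function $1/t_v-A_v=(r\rho_v(t)+b_v)/t_v$ is bounded by $3q$. Cauchy's estimate and \eqref{eq:node} give
\[
\|\bar k(a)-\bar k(a^*)\|_\infty\le\frac{8q}\eta\Bigl\|\frac{t(a)}{t(a^*)}-1\Bigr\|_\infty+Cqe^{-L}.
\]
On the other hand,
\[
\Bigl\|\frac{t(a)}{t(a^*)}-1\Bigr\|_\infty\le\frac{4Bs_*}q\bigl(\|a-a^*\|_\infty+\|\bar k(a)-\bar k(a^*)\|_\infty\bigr).
\]
For small $s_*$, each iteration therefore halves $\|a-a^*\|_\infty$ up to an additive error $Cqe^{-L}$. This includes the error of (F3). By \eqref{eq:node}, the final $s\lambda_va_v$ is within $Ce^{-L}$ of $f_v(s)$. By Lemma~\ref{lem:extra}, the output has error at most $Ce^{-cd}+C^de^{-L}$. Choose $d$ and then $C_1$ to make this at most $c_2/M^2$.

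\emph{Symmetry.} The segment $a^*+he_u$, $0\le h\le q$, lies in $\mathcal B$. Along it, the left side of \eqref{eq:node} is the norm of a function whose second derivative is bounded by a fixed polynomial in $q$. Indeed, $t$ is a ratio of affine functions of $h$, and Cauchy's estimates apply to $A$. By Taylor's formula, the first derivative at $h=0$ is at most $q^{C}e^{-L/2}$.

Let $A'=\partial A/\partial t$ at $(s\lambda,r)$, and let $t'=\partial t/\partial a$ at $a^*$. We have shown that $A't'=1+\mathcal E$, where $\mathcal E$ has entries at most $q^Ce^{-L/2}$. The matrix $t'$ is the Hessian of $\log Z$, so $A't'A'^{\mathsf T}=A'^{\mathsf T}+\mathcal EA'^{\mathsf T}$ is symmetric. Hence $A'-A'^{\mathsf T}$ has entries at most $M^Ce^{-L/2}$ at every node.

These entries are holomorphic in $s$ and bounded by $Cq^2$ near $[s_*,1]$. By Lemma~\ref{lem:extra}, at $s=1$ they are at most $Cq^2e^{-cd}+C^dM^Ce^{-L/2}$. For $u\ne v$ we have $\partial F_v/\partial\log\lambda_u=\lambda_u\lambda_vA'_{vu}$. The claim follows, again by the choice of $d$ and $C_1$.
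\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t^{(i)}$ be the vector $t$ of the regular system $(G_i,q,0)$. Its entries lie in $[1/q,1/(\delta q)]$, and $t^{(0)}=\lambda^{(0)}$.

\emph{One edge changes $t$ little.} We claim that
\begin{equation}\label{eq:edge}
\|\log t^{(i)}-\log t^{(i-1)}\|_2\le C/\sqrt q.
\end{equation}
For a unit vector $g$, let $f=\sum_vg_vq/k_v$, computed in $G_{i-1}$. Changing $\sigma_u$ changes $f$ by at most $(C/q)\sum_{v\in N(u)}|g_v|$. So $\Var f\le C$ by (F2). Passing to $G_i$ conditions on an event whose complement has probability at most $1/(\delta q)$. By Cauchy--Schwarz this changes $\E f$ by at most $C/\sqrt q$. Recomputing $k_v$ at the two ends of the new edge changes $f$ by at most $C/q$. Since $t_v=\E[1/k_v]$, this proves \eqref{eq:edge}.

\emph{Every $t^{(i)}$ is subcritical in $G_i$.} This is clear for $i=0$. If it holds for $i-1$, then Theorem~\ref{thm:state}(2) gives $q\rho_v(t^{(i-1)})\le1+1/L$ in $G_{i-1}$. By \eqref{eq:edge} and Lemma~\ref{lem:zero}, moving to $t^{(i)}$ multiplies each $\rho_v$ by at most $1+C/\sqrt q$. Adding the edge multiplies it by at most $1+C/q^2$. So $q\rho_v(t^{(i)})\le1+\delta/4$ in $G_i$. Together with $\Delta\le(1-\delta)q$, this gives the claim for $i$. Theorem~\ref{thm:state}(2) now yields
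\[
|q\rho_v(t^{(i)})-1|\le1/L,\qquad\|F(t^{(i)})\|_\infty\le e^{-L}.
\]

\emph{The descent converges.} By Lemma~\ref{lem:zero}, there is $c_1=c_1(\delta)>0$ such that every $\lambda$ with $\|\log\lambda-\log t^{(i)}\|_2\le c_1$ has $1/2\le q\rho_v(\lambda)\le1+\delta/4$ and is valid in $G_i$. On this ball,
\[
\frac{\partial F}{\partial\log\lambda}=-q\Cov-\frac{\partial b}{\partial\log\lambda},\qquad c\preceq q\Cov\preceq C,
\]
by Lemma~\ref{lem:linear}. By Cauchy's estimate, $\partial b/\partial\log\lambda$ has absolute row sums at most $C/L$. By the symmetry statement in Lemma~\ref{lem:residual}, its absolute column sums are at most $C/L+c_2$. So for small constants $\gamma$ and $c_2$, the map $\log\lambda\mapsto\log\lambda+\gamma F(\lambda)$ contracts $\ell_2$ distances on the ball by a factor $1-c$.

Each computed step has $\ell_2$ error at most $c_2/M$. By \eqref{eq:edge} and induction on $i$, all iterates stay in the ball, and
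\[
\|\log\lambda^{(i)}-\log t^{(i)}\|_2\le Cc_2/M\le\eps/(2n).
\]

\emph{The output.} The number $t_v^{(i_v)}$ is the ratio of the numbers of proper $q$-colorings of $G[\{1,\dots,v-1\}]$ and $G[\{1,\dots,v\}]$. The product of the reciprocals is $Z(G)$. So the output is within a factor $e^{\pm\eps/2}$ of $Z(G)$.

\emph{Running time.} The algorithm makes $\mathrm{poly}(n,L)$ calls to (F3). Each has at most $q+1\le M^2+1$ spins and relative error of order $e^{-L}=M^{-O_\delta(1)}$. All other numbers can be rounded to $O(L)$ bits within the errors allowed above. The total time is $M^{O_\delta(1)}$. Finally, $\log_2M\ge2$, so the hypothesis $q\ge\log_2^CM$ implies $q\ge L^{C_2}$ for a suitable $C=C(\delta)$.
\end{proof}

\end{document}
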